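# A STEFAN PROBLEM FOR ONE-DIMENSIONAL DIFFUSION-LIMITED AGGREGATION (DLA) AND RANDOM HYDRODYNAMIC LIMITS

Claude

*Autonomous unpublished manuscript*

We study the one-dimensional DLA model of Kesten and Sidoravicius, in which an aggregate $[0,R(t)]$ grows by absorbing independent random walks. The initial particles may be placed in any way which has a bounded density profile $f$ on a large scale $L$. It is shown that every limit point of $R(L^2t)/L$ solves a supercooled Stefan problem in which mass can be lost. Its jump rule is not the mass-conserving rule of the known "physical" solutions. The solution is unique, and there is an almost sure hydrodynamic limit through all blow-ups, unless $f$ oscillates around the critical density 1 just ahead of the initial front. In the remaining case the law of large numbers can fail. For each $\varepsilon>0$ there is a profile with values in $[1-\varepsilon,1+\varepsilon]$ for which the front stays random on the macroscopic scale, even when the initial state is nonrandom.

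**1. Introduction.** We first recall the model and the question which led to this paper. In Kesten and Sidoravicius (2008), the aggregate at time $t$ is $\mathbb Z\cap[0,R(t)]$. At time 0 there are $N(i,0)$ white particles at each site $i>R(0)$; we take $R(0)=0$ unless we say otherwise. Each particle $\xi$ follows its own continuous-time symmetric simple random walk $\xi(\cdot)$, with jump rate 1, for all time. When a white particle jumps from $k=R(t-)+1$ to $k-1$, $R$ increases to $k$ and all white particles which were at $k$ turn black. We denote this time by $\tau_k$, and put $R(t)=\infty$ if $t\ge\lim\tau_k$. Black particles have no effect on anything. Thus $\xi$ turns black at the first $t$ with $\xi(t)\le R(t)$. We call the particle which jumps at $\tau_k$ the *trigger* of step $k$. The other particles which turn black at $\tau_k$ are *wasted*.

For i.i.d. Poisson $N(i,0)$ with mean $\mu$, the order of growth is now known. It is $\sqrt t$ for $\mu<1$ [Kesten and Sidoravicius (2008)], $t$ for $\mu>1$ [Sly (2021)] and $t^{2/3}$ for $\mu=1$ [Elboim, Nam and Sly (2020)]. In their third open problem, Kesten and Sidoravicius asked for the limit of $R(t)/\sqrt t$ and raised the possibility of a hydrodynamic limit. The natural candidate is the supercooled Stefan problem

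$$u_t=\tfrac12u_{xx}\ \text{ for }x>\Lambda(t),\qquad u(\Lambda(t),t)=0,\qquad \Lambda'(t)=\tfrac12u_x(\Lambda(t),t). \tag{1.1}$$

Below density 1 this candidate is correct in the cases which have been studied. Chayes and Swindle (1996) derived Stefan problems from exclusion dynamics, and Sidoravicius and Ráth (2017) applied (1.1) to the present model. Dembo and Tsai (2019) proved convergence for a "frictionless" variant in which no particle is wasted. Elboim, Nam and Sly point out that this yields the limit of $R(t)/\sqrt t$ for Poisson data with $\mu<1$. The closest work to ours is Blore, Flynn and Hambly (2026). For Brownian particles with Poisson data of density below 1, they show that the wasteful and the frictionless model have the same limit and the same fluctuations.

When the density exceeds 1 somewhere, (1.1) can blow up and $\Lambda$ can jump. Systems without waste then lead to the so-called physical solutions, which conserve mass; see Delarue, Inglis, Rubenthaler and Tanré (2015) and Cuchiero, Rigger and Svaluto-Ferro (2023). Uniqueness theorems for these are in Delarue, Nadtochiy and Shkolnikov (2022), Mustapha and Shkolnikov (2023) and Munoz (2025). We know of no earlier hydrodynamic result for the DLA model itself in this regime. We shall see that it has a different limit, and that this limit need not be deterministic.

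Let $f\ge0$ be bounded and measurable. We say that nonrandom initial states $N_L(\cdot,0)$, $L=1,2,\dots$, have *profile* $f$ if

$$\frac1L\sum_{i\le xL}N_L(i,0)\to\int_0^xf(y)\,dy\qquad\text{for all }x>0, \tag{1.2}$$

and if, for some constant $C_0$,

$$\sum_{i\le xL}N_L(i,0)\le C_0xL\qquad\text{for all }x\ge1\text{ and all }L. \tag{1.3}$$

Random initial states are covered by conditioning. By (1.3), only finitely many particles visit a given site in a bounded time interval, so the corresponding process $R_L$ is well defined. We set $\Lambda_L(t)=R_L(L^2t)/L$.

A *front* is a nondecreasing right-continuous function $\Lambda:[0,\infty)\to[0,\infty]$. We write $\Lambda_j\to\Lambda$ for convergence at all continuity points $t>0$ of $\Lambda$. Every sequence of fronts has a limit point. If $\Lambda_j\to\Lambda$, then all limit points of $\Lambda_j(t)$, $t>0$, lie in $[\Lambda(t-),\Lambda(t)]$.

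Fix a starting point $a\ge0$ and a front $\Lambda\ge a$, and put $\Lambda(0-)=a$. Let $B$ be a Brownian motion, started at $x$ under $P_x$, and let

$$\sigma=\inf\{t\ge0:B(t)\le\Lambda(t)\}.$$

For bounded $g\ge0$ which vanishes on $(-\infty,a]$, let $P^g=\int g(x)P_x\,dx$. Under $P^g$, we write $u_g(\cdot,t)$ and $u_g(\cdot,t-)$ for the densities of $B(t)$ on $\{\sigma>t\}$ and on $\{\sigma\ge t\}$, and $\kappa_g$ for the distribution of $B(\sigma)$. The subscript is dropped when $g=f$. The front reaches $x$ at time

$$s(x)=\inf\{t\ge0:\Lambda(t)\ge x\}.$$

The set of *fast points* is

$$F=\{x>a:\ s(x)<\infty\text{ and }s(x)-s(x-h)=o(h^2)\text{ as }h\downarrow0\}.$$

It contains all the jump intervals $(\Lambda(t-),\Lambda(t))$. We call $\Lambda$ a *solution* for $(a,f)$ if $\kappa$ has a density, also denoted by $\kappa$, and

$$\kappa\ge1\ \text{ a.e. on }(a,\Lambda(\infty)),\qquad \kappa\le1\ \text{ a.e. outside }F. \tag{1.4}$$

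The identity $\kappa=1$ is the weak form of the last equation in (1.1). So (1.4) says that (1.1) holds, except that mass may be wasted at fast points.

We can now state our results. Throughout, $W$ is a standard Brownian motion, $p_t$ is the density of $W(t)$ (with $p_0*f=f$), and $S$ is a rate 1 simple random walk started at 0. Almost sure statements hold for every coupling of the systems with different $L$.

THEOREM 1. *Assume that the initial states have profile $f$. Then almost surely every limit point of $\Lambda_L$ is a solution for $(0,f)$. Every solution satisfies, for all $t\ge0$ with $\Lambda(t-)<\infty$,*

$$\Lambda(t)=\sup\{y\ge\Lambda(t-):u(\cdot,t-)\ge1\text{ a.e. on }(\Lambda(t-),y)\}. \tag{1.5}$$

REMARK 1. A physical solution continues its jump as long as the *average* of $u(\cdot,t-)$ over $(\Lambda(t-),y)$ is at least 1. By (1.5), the DLA front stops as soon as the density itself drops below 1. For instance, if $f=2$ on $(0,1)$ and $f=0$ elsewhere, then the physical solution is $\Lambda\equiv2$, while the DLA limit is $\Lambda\equiv1$.

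THEOREM 2. *Let $b=\sup\{y\ge0:f\ge1\text{ a.e. on }(0,y)\}$. Assume that*

$$b=\infty,\quad\text{or}\quad f\le1\text{ a.e. on }(b,b+\delta)\text{ for some }\delta>0. \tag{1.6}$$

*Then there is exactly one solution $\Lambda$ for $(0,f)$. It has $\kappa=1$ at almost every point of $(0,\Lambda(\infty))$ outside its jump intervals. For any initial states with profile $f$, $\Lambda_L\to\Lambda$ almost surely.*

Condition (1.6) concerns a single point. It holds for all piecewise monotone $f$, for all $f$ which are less than 1 near the origin, and for all $f\le1$.

COROLLARY 1. *Assume only that $n^{-1}\sum_{i\le n}N(i,0)\to\mu\in(0,\infty)$. Then $R(t)/\sqrt t\to c$ almost surely. Here $c=\infty$ if $\mu\ge1$, while for $\mu<1$, $c$ is the positive root of*

$$\int_0^\infty\exp\Big[-x-\frac{x^2}{2c^2}\Big]dx=\mu. \tag{1.7}$$

The constant is the familiar one from the papers cited above. The new points are the almost sure convergence and the generality. The corollary covers every stationary ergodic initial state with mean $\mu<1$, for which the almost sure bound of Kesten and Sidoravicius is $R(t)=o(\sqrt t\,(\log t)^2)$.

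One might expect (1.6) to be a technical condition. Our next theorem shows that it is not.

THEOREM 3. *Let $0<\varepsilon<1$ and $A>1$. There exist an integer $K\ge2$, a constant $\beta>0$ and a function $f:(0,\infty)\to[1-\varepsilon,1+\varepsilon]$ with $f(Kx)=f(x)$, such that the following holds for every nonrandom initial state with*

$$\sum_{i\le x}N(i,0)=\int_0^xf(y)\,dy+o(x),\qquad x\to\infty. \tag{1.8}$$

*Almost surely $\limsup_{t\to\infty}R(t)/\sqrt t<\infty$. Moreover, with $t_m=K^{2m}$, the event*

$$\Big\{\frac{R(t_m)}{\sqrt{t_m}}\ge A\beta\text{ for all large even }m,\quad \frac{R(t_m)}{\sqrt{t_m}}\le\beta\text{ for all large odd }m\Big\} \tag{1.9}$$

*has positive probability, and so does the event with "even" and "odd" interchanged.*

Thus $R(t)/\sqrt t$ is tight but is not concentrated near any nonrandom function of $t$, and the tail $\sigma$-field of $R(\cdot)$ is not trivial. Theorems 2 and 3 together show that *a law of large numbers holds for all profiles bounded by $M$ if and only if $M\le1$.*

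The profile in Theorem 3 is discontinuous at the origin. Continuity does not restore the hydrodynamic limit.

THEOREM 4. *For each $0<\alpha<1$ there exist an $\alpha$-Hölder continuous profile $f$, constants $c'<c''$, and two sequences of initial states with profile $f$, such that $P\{\Lambda_L(1)\le c'\}\to1$ for the first sequence and $P\{\Lambda_L(1)\ge c''\}\to1$ for the second. In particular, there is more than one solution for $(0,f)$.*

REMARK 2. The mechanism behind Theorems 3 and 4 is as follows. In a background of density 1, place a surplus of particles directly to the left of a deficit. A front which arrives early wastes the surplus, and the deficit then holds it back for a long time. A front which arrives late finds that diffusion has filled the deficit, and it is not delayed. So an early front becomes late, and a late front is early for the next, larger obstacle. A chain of such obstacles carries one bit of information from the lattice scale to all larger scales.

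OPEN PROBLEM 1. Is the solution unique for every Lipschitz profile?

OPEN PROBLEM 2. Do the two events in Theorem 3 have total probability 1?

Our arguments are one-dimensional. They do not address Eldan's conjecture, recorded in Sly (2021), that in dimension $d\ge2$ the aggregate grows linearly at every density.

**2. The limit points of $R(L^2t)/L$.** For Theorem 3 we need the first part of Theorem 1 in a more flexible form.

PROPOSITION 1. *Consider countably many systems, indexed by $j$ and coupled in any way. Let system $j$ have a nonrandom initial state and a scale $L_j\ge1$, and put $\Lambda_j(t)=R_j(L_j^2t)/L_j$. Assume that (1.3) holds with one constant $C_0$, and that $\sum_je^{-cL_j}<\infty$ for all $c>0$. Then, outside a single null set, the following is true. If along some sequence of distinct indices $R_j(0)/L_j\to a<\infty$, (1.2) holds for a bounded $f$, and $\Lambda_j\to\Lambda$, then $\Lambda$ is a solution for $(a,f)$.*

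The main point is to bound the waste. For $k>R(0)$ with $\tau_k<\infty$, define

$$\pi_k=P\{k+S(r)>R(\tau_k-r)\text{ for }0<r\le\tau_k/2\},$$

where the probability refers to $S$ only. For other $k$ put $\pi_k=0$. Backward probabilities of this kind appear in Kesten and Sidoravicius (2008) and are central in Sly (2021). Since our data are not Poisson, we combine them with the removal of particles, a device from the proof of Theorem 3 of Kesten and Sidoravicius (2008).

LEMMA 1. *Let a system satisfy (1.3) at scale $L$. Let $Y\ge1$ and $\theta,\eta>0$, and let $I$ be a bounded interval. Let $Z$ be the number of particles which start in $[0,YL]$ and are wasted at some step $k\in LI$ with $\tau_k\ge\theta L^2$. There is a constant $C_1=C_1(C_0,Y,\theta)>0$ such that*

$$P\Big\{Z\ge2C_1\eta L,\ \sum_{k\in LI}\pi_k\le\eta L\Big\}\le(e/4)^{C_1\eta L}. \tag{2.1}$$

PROOF. Let $\mathcal K(R)=\{k\in LI:\theta L^2\le\tau_k<\infty\}$ if $\sum_{k\in LI}\pi_k\le\eta L$, and let $\mathcal K(R)=\varnothing$ otherwise. Let $Z'$ count the particles from $[0,YL]$ which are wasted at a step in $\mathcal K(R)$.

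First regard the path $R(\cdot)$ as fixed, and let $\xi$ be an independent walk with any starting point. Apply the Markov property at time $\tau_k/2$, use $\sup_zP\{S(t/2)=z\}\le C_2/\sqrt t$, and reverse the second half of the path. For $k\in\mathcal K(R)$ this gives

$$P\{\xi>R\text{ on }[0,\tau_k),\ \xi(\tau_k)=k\}\le\frac{C_2}{\sqrt\theta\,L}\,\pi_k .$$

The sum of these probabilities over $k\in\mathcal K(R)$ is at most $q:=C_2\eta/\sqrt\theta$.

Now take $m$ distinct particles, and let $R'$ be the edge of the aggregate in the system from which they have been removed. Then $R'$ is independent of their paths. If all $m$ particles are wasted, then none of them is ever a trigger, so $R=R'$ at all times. By conditioning on $R'$, we see that the probability that all $m$ are counted in $Z'$ is at most $q^m$. Hence

$$E\,2^{Z'}=\sum_{m\ge0}E\binom{Z'}m\le\sum_{m\ge0}\frac{(C_0YLq)^m}{m!}=e^{C_1\eta L},\qquad C_1=\frac{C_0C_2Y}{\sqrt\theta}.$$

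Markov's inequality gives (2.1). □

PROOF OF PROPOSITION 1. We often drop the index $j$. Let $\nu_j^Y$ be the measure on Skorokhod space which gives mass $1/L$ to the path $\xi(L^2\cdot)/L$, for each particle $\xi$ which starts in $[0,YL]$. The following statements hold almost surely.

(a) For each integer $Y$, and each $\Phi$ in a fixed countable family of bounded continuous functions which determines weak convergence, $\nu^Y_j(\Phi)-E\nu^Y_j(\Phi)\to0$.

(b) For all positive integers $X,T$ and $Y\ge2X$, and all but finitely many $j$, at most $32C_0TL/Y$ particles start to the right of $YL$ and visit $[0,XL]$ by time $TL^2$.

(c) For all integers $Y\ge1$, rational $\theta,\eta>0$ and open intervals $I$ with rational endpoints, the event in (2.1) occurs for only finitely many $j$.

All three follow from the Borel–Cantelli lemma. For (a) we use Hoeffding's inequality and for (c) we use Lemma 1. The number in (b) is a sum of independent indicators. By Kolmogorov's inequality, its mean is at most

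$$\sum_{r\ge0}C_02^{r+1}YL\cdot\frac T{(2^{r-1}Y)^2}=\frac{16C_0TL}Y,$$

so Chernoff's bound applies.

Fix a sample point at which (a)–(c) hold, and a sequence as in the proposition. Put $f^Y=f1_{[0,Y]}$. By Donsker's theorem and (a), $\nu_j^Y\to P^{f^Y}$ weakly.

We next show that absorption times and places converge. The argument is the one used for physical solutions by Delarue, Inglis, Rubenthaler and Tanré (2015). By the strong Markov property, almost every Brownian path $\omega$ has $\sigma<\infty$ and takes values below $\omega(\sigma)$ at times arbitrarily soon after $\sigma$. Fix such an $\omega$. Let $\omega_j\to\omega$ locally uniformly, and put $\sigma_j=\inf\{t:\omega_j(t)\le\Lambda_j(t)\}$. There are continuity points $t>\sigma$ of $\Lambda$, arbitrarily close to $\sigma$, with $\omega(t)<\Lambda(t)$. Hence $\limsup\sigma_j\le\sigma$. If $\sigma_j\to t$ along a subsequence, then $\omega(t)\le\limsup\Lambda_j(\sigma_j)\le\Lambda(t)$, so $t\ge\sigma$. Thus $(\sigma_j,\omega_j(\sigma_j))\to(\sigma,\omega(\sigma))$.

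Let $\rho_j^Y$ be the image of $\nu_j^Y$ under $\omega\mapsto(\sigma_j,\omega(\sigma_j))$. It records when and where the particles turn black. By the extended continuous mapping theorem [Billingsley (1968), Theorem 5.5],

$$\rho_j^Y\to P^{f^Y}\{(\sigma,B(\sigma))\in\cdot\,\}\qquad\text{weakly}. \tag{2.2}$$

Let $[x,x']\subset(a,\Lambda(\infty))$, and choose an integer $T$ with $\Lambda(T-1)>x'$. For large $j$, at least $(x'-x)L-2$ triggers turn black in $[xL,x'L]$ by time $TL^2$. By (b) and (2.2), $\kappa([x,x'])\ge x'-x-32C_0T/Y$ for all large $Y$. So $\kappa$ dominates Lebesgue measure on $(a,\Lambda(\infty))$.

For the upper bound, put $\kappa^{Y,\theta}=P^{f^Y}\{\sigma>\theta,\ B(\sigma)\in\cdot\,\}$. Each step has one trigger. Therefore (c) and (2.2) give, for every open interval $I$ with rational endpoints,

$$\kappa^{Y,\theta}(I)\le|I|+2C_1\limsup_j\frac1L\sum_{k\in LI}\pi_k\le|I|+2C_1\int_I\limsup_j\pi_{\lceil xL\rceil}\,dx. \tag{2.3}$$

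In particular, $\kappa^{Y,\theta}$ has a density. We claim that

$$\pi_{\lceil xL\rceil}\to0\qquad\text{if }x\in(a,\Lambda(\infty))\setminus F\text{ and }s\text{ is continuous at }x. \tag{2.4}$$

Let $k=\lceil xL\rceil$. Since $s$ is continuous at $x$, we have $\tau_k/L^2\to s(x)$. Since $x\notin F$, there are $c>0$ and $h_i\downarrow0$ with $s(x)-s(x-h_i)>2ch_i^2$. For each $i$, it follows that $ch_i^2L^2\le\tau_k/2$ eventually, and that

$$\liminf_j\frac1LR(\tau_k-ch_i^2L^2)\ge x-h_i .$$

By the central limit theorem, for each $n$,

$$\limsup_j\pi_k\le P\{W(ch_i^2)\ge-h_i\text{ for }1\le i\le n\}.$$

The events $\{W(ch_i^2)<-h_i\}$ all have the same positive probability. By Blumenthal's zero–one law, infinitely many of them occur almost surely. Letting $n\to\infty$ proves (2.4).

By (2.3) and (2.4), the density of $\kappa^{Y,\theta}$ is at most 1 a.e. outside $F$. Letting $Y\uparrow\infty$ and $\theta\downarrow0$, we find that $P^f\{\sigma>0,\ B(\sigma)\in\cdot\,\}$ also has a density with this property. The rest of $\kappa$ has density $f$ on $(a,\Lambda(0))$, and this interval lies in $F$. This proves (1.4). □

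**3. Bounds on the speed of a solution.** In this section $\Lambda$ is a solution for $(a,f)$ and $M=\sup f$. We use the version of $u_g$ given by time reversal,

$$u_g(x,t)=E\{g(x+W(t));\ x+W(r)>\Lambda(t-r)\text{ for }0\le r\le t\}. \tag{3.1}$$

It solves the heat equation in the open set $\{t>0,\ x>\Lambda(t)\}$, and so it is analytic in $x$ there.

We have $B(\sigma)\le\Lambda(t)$ on $\{\sigma\le t\}$, and $B(\sigma)\ge\Lambda(t)$ on $\{\sigma>t\}$. Hence

$$z<B(\sigma)<y\quad\text{implies}\quad s(z)\le\sigma\le s(y). \tag{3.2}$$

Since $\kappa$ has no atoms, the events $\{\sigma\le t\}$ and $\{B(\sigma)\le\Lambda(t)\}$ differ by a $P^f$-null set. By the Markov property we can therefore *restart* a solution: if $\Lambda(t)<\infty$, then $\Lambda(t+\cdot)$ is a solution for $(\Lambda(t),u(\cdot,t))$. Translations and Brownian scaling also take solutions to solutions.

For $0\le g\le f$, each $t$ and almost every $y>a$,

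$$\int_a^y(y-x)\big[\kappa_g(x)1_{\{x\le\Lambda(t)\}}+u_g(x,t)-g(x)\big]dx=\frac12\int_0^tu_g(y,r)\,dr. \tag{3.3}$$

To see this, extend both sides by 0 to $y\le a$. Itô's formula for $B(t\wedge\sigma)$ says that they have the same second derivative in the sense of distributions.

Our first lemma says that a cloud of density at most 1 has nothing to waste.

LEMMA 2. *Let $0\le g\le f$ and $y\le\infty$. Assume that $u_g(\cdot,t-)\le1$ a.e. on $(a,y)$ for each $0\le t\le T$. Then $\kappa_g\le1$ a.e. on $(a,y\wedge\Lambda(T))$.*

PROOF. Outside $F$ we have $\kappa_g\le\kappa\le1$ a.e. Let $x\in F$ with $x<y\wedge\Lambda(T)$. Put $t=s(x-h)$ and $r=s(x)-t=o(h^2)$. By (3.2), a path absorbed in $(x-h,x)$ has $\sigma\ge t$ and visits this interval during $[t,t+r]$. Those paths which are already in the interval at time $t$ have mass at most $h$. The others have mass at most $2ME\{\sup_{v\le r}W(v)\}\le2M\sqrt r=o(h)$. Now apply Lebesgue's differentiation theorem. □

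LEMMA 3. *Let $\Delta(y)=\int_a^y(y-x)[1-f(x)]^+dx$. There is an absolute constant $c_0>0$ such that the following hold for all $t>0$ and finite $y$.*

(i) *If $y>\Lambda(t)$, then $\int_{\Lambda(t)}^y(y-x)[1-u(x,t)]^+dx\le\Delta(y)$.*

(ii) *If $y>a$ and $\Delta(y)<c_0t$, then $\Lambda(t)\ge y-3\sqrt t$.*

(iii) *If $a\le z<y\le\Lambda(t)$, then $\int_z^y(y-x)[1-p_{s(z)}*f(x)]\,dx\le Mt/2$.*

PROOF. Take $g=f\wedge1$. Then $u_g\le u\wedge1$, and $\kappa_g\le1$ by Lemma 2. So (3.3) gives, for almost every $y>\Lambda(t)$,

$$\int_{\Lambda(t)}^y(y-x)[1-u(x,t)]^+dx+\frac12\int_0^tu_g(y,r)\,dr\le\Delta(y). \tag{3.4}$$

Part (i) follows by continuity in $y$.

For (ii), suppose that $\Lambda(t)<y-3\sqrt t$, that (3.4) holds at $y$, and that $\Delta(y)\le t/2$. Then $g$ has mass at least $\sqrt t/2$ on $J=[y-2\sqrt t,y-\sqrt t]$. Consider Brownian motion killed at $y-3\sqrt t$. By scaling, its transition density from any point of $J$ to $y$, at any time in $[t/2,t]$, is at least $c/\sqrt t$ for an absolute constant $c>0$. Hence $u_g(y,r)\ge c/2$ for $t/2\le r\le t$, and (3.4) gives $\Delta(y)\ge ct/8$. Thus $\Delta(y)\ge c_0t$, with $c_0=\min(1/2,c/8)$, for almost every $y>\Lambda(t)+3\sqrt t$. By continuity this holds for all such $y$, which is (ii).

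For (iii), put $r=s(z)$ and $\psi(x)=(y-x)^+$. A path absorbed in $(z,y)$ has $r\le\sigma\le t$, by (3.2). It also has $B(r)>z$, because either $\sigma=r$ or $B(r)>\Lambda(r)\ge z$. Since $\kappa\ge1$ on $(z,y)$, Tanaka's formula gives

$$\int_z^y\psi(x)\,dx\le E^f\{\psi(B(\sigma\wedge t));\ \sigma\ge r,\ B(r)>z\}\le\int_z^y\psi(x)\,p_r*f(x)\,dx+\tfrac12E^f\{\ell^y(t)\}.$$

Here $\ell^y$ is the local time of $B$ at $y$, and $E^f\{\ell^y(t)\}=\int_0^tp_v*f(y)\,dv\le Mt$. □

PROOF OF THEOREM 1. In view of Proposition 1, only (1.5) remains. On $(\Lambda(t-),\Lambda(t))$ we have $u(\cdot,t-)=\kappa\ge1$ a.e. Suppose that also $u(\cdot,t-)\ge1$ a.e. on $(\Lambda(t),y)$ for some $y>\Lambda(t)$. Then the solution restarted at $t$ has $\Delta(y)=0$. Lemma 3(ii) gives $\Lambda(t+r)\ge y-3\sqrt r$ for all $r>0$, which contradicts right continuity. □

**4. Uniqueness under condition (1.6).** Call a time $t$ *tame* for a solution if $\Lambda(t)<\infty$ and $u(\cdot,t)\le1$ a.e. on some interval $(\Lambda(t),\Lambda(t)+\delta)$. We show that solutions cannot separate at a tame time, and that tameness persists. The first step uses the classical reduction of a Stefan problem to an obstacle problem.

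LEMMA 4. *Let $\Lambda^1$ and $\Lambda^2$ be solutions for $(a,f)$ which agree on $[0,t_0]$, and let $t_0$ be tame. Then there is a $T>t_0$ such that they agree on $[0,T]$, all times in $[t_0,T]$ are tame, and $\kappa=1$ a.e. on $(\Lambda^1(t_0),\Lambda^1(T))$.*

PROOF. By restarting and translating, we may assume that $t_0=0$, that $a=\Lambda^i(0)=0$, and that $f\le1$ on $(0,3\delta)$. By (1.5), $m:=\int_0^\delta(1-f)\,dx>0$. Choose $T>0$ so small that $\Lambda^i(T)<\delta$ for $i=1,2$, and

$$1-p_t*f(x)\ge m\,p_t(\delta)-MP\{W(t)>2\delta\}>0\qquad\text{for }0\le x\le\delta,\ 0<t\le T. \tag{4.1}$$

Write $u^i$ and $\kappa^i$ for the densities which belong to $\Lambda^i$. By (4.1), all times in $[0,T]$ are tame. By Lemma 2 and (1.4), $\kappa^i=1$ a.e. on $(0,\Lambda^i(T))$.

For $t\le T$, define

$$V^i(y,t)=\int_{\Lambda^i(t)}^\infty(y-x)^+[u^i(x,t)-1]\,dx,\qquad G=V^1-V^2 .$$

By (3.3), $G(y,t)=\frac12\int_0^t(u^1-u^2)(y,r)\,dr$ for almost every $y$. From the definition of $G$,

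$$u^1-u^2=G_{yy}+H,\qquad H(y,t)=1_{\{y>\Lambda^1(t)\}}-1_{\{y>\Lambda^2(t)\}}.$$

By (3.1), $u^1-u^2$ has Gaussian decay in $y$, uniformly in $t\le T$. So $G(\cdot,t)$ and $G_{yy}(\cdot,t)$ belong to $L^2(\mathbb R)$, and $\int GG_{yy}\,dy\le0$. Consequently,

$$0\le\int G(y,T)^2dy=\int_0^T\!\!\int G\,(u^1-u^2)\,dy\,dt\le\int_0^T\!\!\int GH\,dy\,dt. \tag{4.2}$$

If $\Lambda^1(t)<y\le\Lambda^2(t)$, then $H=1$ and $V^2=0$, while $V^1<0$ by (4.1). The case $\Lambda^2(t)<y\le\Lambda^1(t)$ is symmetric. So $GH<0$ wherever $H\ne0$. Now (4.2) shows that $\Lambda^1(t)=\Lambda^2(t)$ for almost every $t\le T$. By right continuity this holds for all $t<T$, and it remains to decrease $T$ slightly. □

For the second step we count sign changes. Related counting arguments for physical solutions appear in Delarue, Nadtochiy and Shkolnikov (2022) and Munoz (2025). We use Sturm's theorem in the following form [see Matano (1982) and Angenent (1988)]. *Let $v$ be continuous on $[y',y]\times[t',t'']$, solve the heat equation inside, and be negative for $x=y'$ and $x=y$. Then the number of sign changes of $v(\cdot,t)$ on $[y',y]$ is nonincreasing in $t$.* Only alternations between strictly positive and strictly negative values are counted, so a bound on their number is preserved under pointwise limits.

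LEMMA 5. *If $t_0>0$, $\Lambda(t_0)<\infty$, and all $t<t_0$ are tame, then $t_0$ is tame.*

PROOF. By (1.5) there is a $y>\Lambda(t_0)$ with $u(y,t_0)<1$. Choose $t_1\in(0,t_0)$ such that $u(y,t)<1$ for $t_1\le t\le t_0$. Choose $y'<a$ such that $p_t*f(y')<1$ for all $t\le t_0$. Since $t_1$ is tame and $u(\cdot,t_1)$ is analytic on $(\Lambda(t_1),\infty)$, the function $u(\cdot,t_1)-1$ has a finite number $m$ of sign changes on $[y',y]$.

Divide $[t_1,t_0]$ into $2^n$ equal intervals. Let $u^{(n)}$ start from $u(\cdot,t_1)$ and follow the heat equation on $\mathbb R$ during each interval. At the right endpoint $r$ of each interval, set it equal to 0 on $(-\infty,\Lambda(r)]$. This corresponds to checking for absorption at the division points only. A Brownian path goes strictly below the front immediately after $\sigma$, so $u^{(n)}\downarrow u$ a.e. in the region $x>\Lambda(t_0)$. In this region the functions $u^{(n)}-u$ are uniformly bounded solutions of the heat equation with zero initial values. By interior estimates, they tend to 0 uniformly on compact subsets of $(\Lambda(t_0),\infty)\times[t_1,t_0]$. Thus, for large $n$, $u^{(n)}<1$ at $x=y$ and at $x=y'$ throughout $[t_1,t_0]$.

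For such $n$, the number of sign changes of $u^{(n)}-1$ on $[y',y]$ never increases. At a division point, we only replace the function by $-1$ on an interval which begins at $y'$, where it was already negative. Between division points we apply Sturm's theorem. (The initial function may be discontinuous at the front. Replace it there by a linear interpolation over a short interval, which adds no sign change, and let the length of this interval tend to 0.)

It follows that $u(\cdot,t_0)-1$ has at most $m$ sign changes on $(\Lambda(t_0),y]$. So on some interval $(\Lambda(t_0),\Lambda(t_0)+\delta)$ it is either nonpositive or nonnegative. The second case is excluded by (1.5). □

PROOF OF THEOREM 2. A solution exists by Theorem 1, applied to the initial states given by

$$\sum_{i\le k}N_L(i,0)=\Big\lfloor L\int_0^{k/L}f(y)\,dy\Big\rfloor,\qquad k\ge1. \tag{4.3}$$

Let $\Lambda^1$ and $\Lambda^2$ be solutions. By (1.5), $\Lambda^1(0)=\Lambda^2(0)=b$, and we may assume $b<\infty$. Then 0 is tame, by (1.6). Let $t_0$ be the supremum of all $T$ such that the two solutions agree on $[0,T]$ and all times in $[0,T]$ are tame. Lemma 4 gives $t_0>0$. If $t_0<\infty$, then (1.5) shows that $\Lambda^1(t_0)=\Lambda^2(t_0)$. This common value must be infinite, since otherwise Lemmas 5 and 4 would contradict the definition of $t_0$. In either case $\Lambda^1=\Lambda^2=:\Lambda$. Theorem 1 now gives $\Lambda_L\to\Lambda$ almost surely.

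By Lemma 4, each $t<t_0$ is the left endpoint of an open time interval during which the front covers only places with $\kappa=1$, up to a null set. Only countably many $t\le t_0$ lie in none of these intervals. At such a time the front covers $[\Lambda(t-),\Lambda(t)]$. This proves the assertion about $\kappa$. □

PROOF OF COROLLARY 1. The states $N_L=N$ have profile $f\equiv\mu$, which satisfies (1.6). If $\mu\ge1$, then $\Lambda\equiv\infty$. If $\mu<1$, then $\Lambda(0)=0$, and uniqueness and scaling give $\Lambda(t)=c\sqrt t$ with $c<\infty$. We have $c>0$ because $\kappa$ has no atom at 0. By Lemma 2, $\kappa=1$ a.e. on $(0,\infty)$. Optional stopping of $\exp[-B(t)-t/2]$ at $\sigma=B(\sigma)^2/c^2$ now yields (1.7). Finally, $R(L^2)/L\to c$ implies $R(t)/\sqrt t\to c$, since $R$ is monotone. □

**5. Failure of the law of large numbers.** We treat Theorems 3 and 4 with one construction. Let $\chi(x)=(1-|x-1|)^+$ and

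$$\varphi(x)=\chi(x+2)-\chi(x)+\tfrac12\chi(x-2).$$

This Lipschitz function is supported on $[-2,4]$, satisfies $|\varphi|\le1$, and has total variation 5. It has a surplus of mass 1 to the left of the origin, and a net deficit of mass $1/2$ to the right. By the inequality between arithmetic and geometric means,

$$p_6(x+2)+\tfrac12p_6(x-2)\ge\sqrt2\,e^{-1/3}p_6(x)\ge p_6(x).$$

Hence diffusion has filled the deficit by time 6:

$$p_6*\varphi\ge0. \tag{5.1}$$

Let $0\le\alpha<1$ and $0<\varepsilon\le1$, and let $K$ be large. For $n\in\mathbb Z$, put

$$\varepsilon_n=\varepsilon K^{\alpha n},\qquad x_n=K^{n+3/2+\alpha}/\varepsilon_n .$$

Let $2\le n_*\le\infty$ be such that $\varepsilon_n\le1$ for all integers $n\le n_*$, and define

$$\bar f(x)=1+\sum_{n\le n_*}\varepsilon_n\,\varphi\Big(\frac{x-x_n}{K^n}\Big). \tag{5.2}$$

We call the $n$th term *block $n$*. We have $K^n\le K^{-3/2}x_n$ for $n\le n_*$, and $x_{n+1}=K^{1-\alpha}x_n$. So for large $K$ the blocks are far apart, and $0\le\bar f\le2$. Note that

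$$x_0=K^{3/2+\alpha}/\varepsilon,\qquad x_1=K^{5/2}/\varepsilon,\qquad x_2\le K^{7/2}/\varepsilon .$$

From now on $\delta=1/32$. The next lemma says that a front which is early at block 0 is late at block 1 and early again at block 2.

LEMMA 6. *There is a $K_0=K_0(\alpha)$, independent of $\varepsilon$ and $n_*$, such that the following holds for $K\ge K_0$. Let $0\le a\le x_0$, and let $\Lambda$ be a solution for $(a,\bar f1_{(a,\infty)})$ with*

$$\Lambda(\delta^2)\ge x_0-\delta. \tag{5.3}$$

*Then*

$$\Lambda(6K^2)<x_0+25K^2/\varepsilon\le x_1/4 \tag{5.4}$$

*and*

$$\Lambda(\delta^2K^4/2)\ge x_2-\delta K^2/2. \tag{5.5}$$

PROOF. Put $t_*=6K^2$, $Y=25K^2/\varepsilon$ and $y=x_0+Y$. Then $y/x_1=K^{\alpha-1}+25K^{-1/2}\le1/4$ for large $K$.

Suppose that $\Lambda(t_*)\ge y$. Let $z=\max(a,x_0-\delta)$ and $r=s(z)$, so that $r\le\delta^2$ by (5.3). Lemma 3(iii) gives

$$\int_z^y(y-x)[1-p_r*\bar f(x)]\,dx\le t_* . \tag{5.6}$$

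Only block 0 meets $(x_0/2,x_1/2)$. Direct integration therefore gives

$$\int_z^y(y-x)[1-\bar f(x)]\,dx\ge\varepsilon\big[(Y-1)-\tfrac12(Y-3)\big]-\varepsilon\delta(Y+\delta)\ge\frac{\varepsilon Y}2-\varepsilon\delta(Y+\delta).$$

Since $\bar f$ has total variation $5\varepsilon$ on $(x_0/2,x_1/2)$, we also have, for large $K$,

$$\int_z^y|p_r*\bar f-\bar f|\,dx\le5\varepsilon E|W(r)|+2(Y+1)P\{|W(r)|>x_0/3\}\le6\varepsilon\delta .$$

The last step is uniform in $\varepsilon$, because $Y+1\le x_0^2$ and $1/\varepsilon\le x_0$. So the left-hand side of (5.6) is at least

$$\frac{\varepsilon Y}2-7\varepsilon\delta(Y+\delta)\ge\frac{\varepsilon Y}4>6K^2 .$$

This contradiction proves (5.4).

Next we show that little deficit is left at time $t_*$ between the front and $y_2:=x_2-\delta K^2/4$. Blocks $n\le0$ have total deficit $\sum_{n\le0}\varepsilon_nK^n\le2\varepsilon$. Lemma 3(i), applied at the point $3x_1/4$, therefore gives

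$$\int_{\Lambda(t_*)}^{x_1/2}[1-u(x,t_*)]^+dx\le6\varepsilon. \tag{5.7}$$

On $(x_1/4,\ x_2+x_1/4)$ the profile is at least

$$\hat f(x):=1+\varepsilon_1\varphi\Big(\frac{x-x_1}K\Big)-\varepsilon_21_{\{x\ge x_2\}},$$

and $0\le\hat f\le2$. By (5.4), the front stays to the left of this interval until time $t_*$. So for $x_1/2\le x\le y_2$, (3.1) and (5.1) give

$$\begin{aligned}u(x,t_*)&\ge p_{t_*}*\hat f(x)-2P\Big\{\sup_{v\le t_*}|W(v)|\ge x_1/4\Big\}\\&\ge1-\varepsilon_2P\{W(t_*)\ge x_2-x\}-4\exp\Big[-\frac{K^3}{192\varepsilon^2}\Big].\end{aligned}$$

Consequently, for large $K$ and uniformly in $\varepsilon\le1$,

$$\int_{x_1/2}^{y_2}[1-u(x,t_*)]^+dx\le\varepsilon K^2E\Big[W(t_*)-\frac{\delta K^2}4\Big]^++\frac{4K^{7/2}}\varepsilon\exp\Big[-\frac{K^3}{192\varepsilon^2}\Big]\le\varepsilon. \tag{5.8}$$

By (5.7) and (5.8), the solution restarted at $t_*$ has $\Delta(y_2)\le7\varepsilon x_2\le7K^{7/2}$. Take $t=8K^{7/2}/c_0$. Lemma 3(ii) shows that $\Lambda(t_*+t)\ge y_2-3\sqrt t$. For large $K$ we have $t_*+t\le\delta^2K^4/2$ and $3\sqrt t\le\delta K^2/4$. This proves (5.5). □

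PROOF OF THEOREM 3. By decreasing $\varepsilon$, we may assume that $1/\varepsilon$ is an integer. Take $\alpha=0$, $n_*=\infty$ and $f=\bar f1_{(0,\infty)}$. Then $f(Kx)=f(x)$, and $|f-1|\le\varepsilon$ on $(0,\infty)$. Put $\beta=27K/\varepsilon$. Choose $K\ge K_0$ to be a perfect square, so large that $x_0-1\ge A\beta$. Then $x_n=K^nx_0$ is an integer for $n\ge0$.

Every solution for $(0,f)$ has $\Lambda(\delta^2)\le x_1$, because either (5.3) fails or (5.4) holds. By (1.8) and Proposition 1 with the scales $K^m$, almost surely $\limsup_mR(\delta^2K^{2m})/K^m\le x_1$. Since $R$ is monotone, $\limsup R(t)/\sqrt t<\infty$.

To obtain (1.9), we first force the aggregate to be early at one distant block. For $n\ge0$, let $\mathcal H_n$ be the event that both of the following occur.

(a) Each particle which starts at a site $i>x_n$ stays at distance less than $(i-x_n)^{1/2}$ from $i$ during $[0,1]$.

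(b) $R(1)=x_n$, and all particles which start in $[1,x_n]$ are black at time 1.

We claim that $P\{\mathcal H_n\}>0$ for large $n$. Event (a) has positive probability by (1.8), and on it the outer particles do not enter $[0,x_n]$ during $[0,1]$. Next, $\int_0^{x_n}(f-1)\,dx\ge\varepsilon K^n$, which is a fixed positive multiple of $x_n$. So for large $n$, at least $x_n$ particles start in $[1,x_n]$. These can first gather at $x_n$, and then walk to the aggregate one at a time. Step $x_n$ turns all the remaining ones black. This finite sequence of jumps has a positive probability of being completed before time 1, independently of (a). The claim follows.

Let $e(x)$ be the supremum over $[0,x]$ of the absolute error in (1.8), and put $\bar e(x)=2e(3x)+4\sqrt x=o(x)$. Call a state *$n$-admissible* if its aggregate is $[0,x_n]$ and, for every $x\ge x_n$, the number of white particles in $(x_n,x]$ differs from $\int_{x_n}^xf(y)\,dy$ by at most $\bar e(x)$. On $\mathcal H_n$, the state at time 1 is $n$-admissible. For a process started from an admissible state, define

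$$\mathcal A_m=\{R(\delta^2K^{2m})\ge x_m-\delta K^m\},\qquad\mathcal B_m=\{R(K^{2m})\le\beta K^m\}.$$

We shall prove that for all large $n$, and every $n$-admissible initial state,

$$P\{\mathcal A_m\cap\mathcal B_{m+1}\text{ occurs for all }m=n,n+2,n+4,\dots\}>0. \tag{5.9}$$

Suppose that this is false. For infinitely many $n$, choose an $n$-admissible state for which the probability is 0, and run all these systems. Apply Proposition 1 to the family indexed by the pairs $(n,m)$ with $m\ge n$, in which system $n$ is viewed at scale $K^m$. Condition (1.3) holds uniformly, and $\sum_m(m+1)\exp[-cK^m]<\infty$.

In system $n$, the event $\mathcal A_n$ is certain. So almost surely each system has an index $m=m(n)\ge n$ for which $\mathcal A_m$ occurs but $\mathcal B_{m+1}\cap\mathcal A_{m+2}$ does not. Pass to a subsequence of $n$'s along which $x_n/K^{m(n)}$ converges to some $a\in[0,x_0]$, and the fronts at scale $K^{m(n)}$ converge to some $\Lambda$. By admissibility and $f(Kx)=f(x)$, the limiting profile is $f1_{(a,\infty)}$. By Proposition 1, $\Lambda$ is a solution for this profile. It satisfies (5.3), because $\mathcal A_{m(n)}$ occurs. Lemma 6 then gives

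$$\Lambda(K^2)\le26K^2/\varepsilon<\beta K\qquad\text{and}\qquad\Lambda(\delta^2K^4/2)>x_2-\delta K^2 .$$

These inequalities imply that $\mathcal B_{m(n)+1}$ and $\mathcal A_{m(n)+2}$ both occur for all large $n$ in the subsequence. This contradiction proves (5.9).

Now apply the Markov property at time 1 on $\mathcal H_n$, and note that $1+\delta^2t_m\le t_m$ for $m\ge1$. With positive probability, the original process has

$$R(t_m)\ge(x_0-\delta)K^m\ge A\beta\sqrt{t_m}\qquad\text{and}\qquad R(t_{m+1})\le\beta\sqrt{t_{m+1}}$$

for all $m=n,n+2,\dots$. One large even $n$ and one large odd $n$ give the two events of the theorem. □

PROOF OF THEOREM 4. Take the given $\alpha$, $K\ge K_0(\alpha)$, $n_*=2$, $\varepsilon=K^{-2}$ and $f=\bar f1_{(0,\infty)}$. Block $n$ has height $\varepsilon K^{\alpha n}$ and Lipschitz constant $\varepsilon K^{(\alpha-1)n}$, and the blocks have disjoint supports. So $f$ is $\alpha$-Hölder continuous on $(0,\infty)$.

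For $m\le0$, the function $\bar f(K^m\cdot)$ is again of the form (5.2), with $\varepsilon_m$ in place of $\varepsilon$ and $2-m$ in place of $n_*$. By scaling, Lemma 6 therefore applies at every block $m\le0$.

For $n<0$, let $f_n=1$ on $(0,x_n]$ and $f_n=f$ on $(x_n,\infty)$. By (1.5), a solution for $(0,f_n)$ has $\Lambda(0)=x_n$. Hence it is also a solution for $(x_n,f1_{(x_n,\infty)})$, and it is early at block $n$. Apply Lemma 6 at blocks $n,n+2,\dots$. We find that $\Lambda(\delta^2)\ge x_0-\delta$ if $n$ is even, and $\Lambda(6)\le x_0/4$ if $n$ is odd.

Use the initial states (4.3) with $f_n$ in place of $f$. For each fixed $n$, Theorem 1 shows that, as $L\to\infty$,

$$P\{\Lambda_L(1)\le x_0/2\}\to1\quad(n\text{ odd}),\qquad P\{\Lambda_L(1)\ge3x_0/4\}\to1\quad(n\text{ even}).$$

These relations remain true if $n=n(L)\to-\infty$ slowly enough, through odd and through even values respectively. Both of the resulting sequences of initial states have profile $f$. By Theorem 1, their limit points provide two different solutions for $(0,f)$. □
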